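# Cyclotomic multiple zeta values span all cyclotomic mixed Tate periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that multiple zeta values at roots of unity, taken over all levels, span the effective periods of all mixed Tate motives over $\mathbb Q^{\rm ab}$ whose Kummer classes are cyclotomic. This includes every mixed Tate motive over $\mathbb Q$ or over the ring of integers of an abelian number field. The depth filtration equals the coradical filtration. Modulo $2\pi i$ and lower depth, all motivic relations come from the two subdivisions of Guo, Paycha and Zhang and from linear changes of variables. The proof rests on a vanishing theorem for the homology of $GL_n(\mathbb Q)$.

## 1. Introduction

### 1.1. The problem and earlier results

Guo, Paycha and Zhang [GPZ] attach zeta values to rational cones. They conjecture that all relations among these values come from subdividing two cones: the cone of summation, and the cone that encodes the summand. Terasoma [Te] showed that conical zeta values, even when twisted by characters of finite order, are $\mathbb Q^{\rm ab}$-linear combinations of the *cyclotomic multiple zeta values*

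$$\sum_{m_1,\dots,m_n\ge1}\frac{z_1^{m_1}\cdots z_n^{m_n}}{m_1^{k_1}(m_1+m_2)^{k_2}\cdots(m_1+\dots+m_n)^{k_n}},\qquad z_i\in\mu_N,\quad (k_n,z_n)\ne(1,1).\tag{1}$$

These are themselves twisted conical sums, taken in order of increasing $\sum m_i$. We call $N$ the level, $n$ the depth and $\sum k_i$ the weight. We ask which numbers they span and which relations they satisfy.

Let $\Gamma_N\subset\mathbb Q(\mu_N)^\times\otimes\mathbb Q$ be spanned by the numbers $1-z$ with $1\neq z\in\mu_N$. Let $\mathrm{MT}_N$ be the category of mixed Tate motives over $\mathbb Q(\mu_N)$ whose Kummer subquotients have classes in $\Gamma_N$. The values (1) are periods of $\mathrm{MT}_N$ [DG]. The following was known.

* The values of level $N$, together with $2\pi i$, generate the effective periods of $\mathrm{MT}_N$ for $N=1$ (Brown [Br2]), for $N=2,3,4,8$ (Deligne [De]), and for powers of $2$ or $3$ (Hirose [H1]).
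* The motivic form of this statement is **false** for every prime $N\ge5$ (Goncharov [G2]; see [H1, §1]). Cusp forms give obstructions.
* Kupers, Rudenko and Sierra [KRS] proved that mixed Tate periods over a number field $F$ are expressed by multiple polylogarithms with arbitrary arguments in $F$.
* Au [Au] showed that polylogarithms at certain special points, such as $1/3$, $1/5$ and $8/9$, are combinations of the values (1).
* Complete sets of motivic relations are known at level $2$ [HS] and level $1$ [OA, H2]. At higher levels the standard double shuffle and distribution relations do not suffice [Zh].

### 1.2. Results

We show that every obstruction disappears when the level is allowed to grow.

Fix $\mathbb Q^{\rm ab}\subset\mathbb C$ and put $\mathrm{MT}_{\rm cyc}=\varinjlim\mathrm{MT}_N$. Let $A$ be the graded Hopf algebra of functions on its unipotent Galois group. Equivalently, $A$ is the ring of effective motivic periods modulo $2\pi i$. Let $\mathrm{Prim}\subset A$ be the space of primitive elements, and let $C_n$ be the coradical filtration. The iterated reduced coproduct gives an injection

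$$\Delta^{[n]}:C_n/C_{n-1}\hookrightarrow\mathrm{Prim}^{\otimes n}.$$

Let $D_n\subset A$ be spanned by the motivic cyclotomic multiple zeta values of depth at most $n$ and any level. Call (1) *regular* if the $z_i$ are pairwise distinct and different from $1$.

**Theorem A.** *Motivic cyclotomic multiple zeta values span $A$. More precisely, for every $n$ we have $D_n=C_n$, the map $\Delta^{[n]}:D_n/D_{n-1}\to\mathrm{Prim}^{\otimes n}$ is an isomorphism, and $D_n/D_{n-1}$ is spanned by regular values.*

**Corollary.**

1. *The motivic Galois group of $\mathrm{MT}_{\rm cyc}$ acts faithfully on the family of fundamental groupoids of $\mathbb G_m\setminus\mu_N$, $N\ge1$.*
2. *Every effective period of weight $w$ of $\mathrm{MT}_{\rm cyc}$ is a $\mathbb Q$-linear combination of values (1) of weight $w$. This applies to all mixed Tate motives over $\mathbb Q$, over $\mathbb Z[\mu_N]$, and over $\mathbb Z[\mu_{p^r},1/p]$.*
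3. *Every convergent multiple polylogarithm at rational arguments is a $\mathbb Q$-linear combination of values (1) of the same weight.*

The category cannot be enlarged, because the values (1) already belong to it.

To describe the relations, let $V=\mathbb Q^n$ and $X_V=\mathrm{Hom}_{\mathbb Q}(V,\mathbb A_f)$, where $\mathbb A_f$ is the ring of finite adeles. Consider the following data:

* a basis $v=(v_1,\dots,v_n)$ of $V$, with coordinates $y_1,\dots,y_n$;
* pairwise distinct nonzero $\alpha_1,\dots,\alpha_n\in\mathbb Q/\mathbb Z=\mathbb A_f/\hat{\mathbb Z}$, with $z_j=e^{2\pi i\alpha_j}$;
* an element $f\in\mathrm{Sym}\,V$, acting as a differential operator through $v_j\mapsto-\partial/\partial y_j$.

They define a twisted sum over the cone spanned by $v$:

$$Z(v,\alpha,f)=\sum_{m\in\mathbb Z_{>0}^n}z^m\Big(f\cdot\frac1{y_1(y_1+y_2)\cdots(y_1+\dots+y_n)}\Big)(m).$$

This is a combination of regular values, and we use the same notation for the corresponding element of $D_n$. Let $1_{v,\alpha}$ be the indicator function of $\{x\in X_V:x(v_j)\in\alpha_j+\hat{\mathbb Z}\text{ for all }j\}$. Let $\mathrm{Con}_n$ be the $\mathbb Q$-span of the tensors

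$$\langle v,\alpha,f\rangle=\frac1{v_1\cdots v_n}\otimes\frac1{y_1(y_1+y_2)\cdots(y_1+\dots+y_n)}\otimes1_{v,\alpha}\otimes f.$$

The first two factors are rational functions on $V^*$ and on $V$.

**Theorem B.** *The assignment $\langle v,\alpha,f\rangle\mapsto Z(v,\alpha,f)$ induces an isomorphism*
$$(\mathrm{Con}_n)_{GL_n(\mathbb Q)}\xrightarrow{\ \sim\ }D_n/D_{n-1}.$$

The two fractions are the Laplace transforms of the two cones of [GPZ]. Linear relations among such fractions are exactly subdivisions, modulo cones containing a line [GPZ, §3]. Relations among the $1_{v,\alpha}$ express changes of lattice. Thus Theorem B is a motivic, depth-graded form of the double subdivision conjecture, with characters allowed.

We do not prove the numerical conjecture of [GPZ], which contains open transcendence statements. We also give no bound on the level needed in Theorem A.

### 1.3. Method

Both theorems follow from a vanishing theorem, Theorem C in §3. Sections 2–4 carry out this reduction, and §§5–6 prove Theorem C.

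Several ideas come from earlier work. The link between cyclotomic values and arithmetic subgroups of $GL_n$ is due to Goncharov [G1, G2]. The use of Koszul duality for polylogarithms on tori comes from Charlton, Radchenko and Rudenko [CRR]. The Eisenstein nature of cyclotomic symbols in depth two appears in [Bu, SV]. Computing homology of $S$-arithmetic groups and of $GL_n(\mathbb Q)$ by automorphic forms goes back to [BFG, BY], and is also an input to [KRS].

## 2. The coproduct in top depth

Write $I(a_0;a_1,\dots,a_m;a_{m+1})\in A$ for motivic iterated integrals, with each $a_j$ zero or a root of unity. The depth is the number of nonzero letters among $a_1,\dots,a_m$. We use two published facts.

**(M1)** [G3] The coproduct is
$$\Delta I(a_0;a_1,\dots,a_m;a_{m+1})=\sum I(a_0;a_{i_1},\dots,a_{i_r};a_{m+1})\otimes\prod_{j=0}^rI(a_{i_j};a_{i_j+1},\dots,a_{i_{j+1}-1};a_{i_{j+1}}),$$
summed over $0=i_0<\dots<i_{r+1}=m+1$. We call the factors on the right the gaps.

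**(M2)** [DG, Thm. 6.8] The space $\mathrm{Prim}$ is spanned by the elements $\mathrm{Li}_k(z)=-I(0;z^{-1},0^{k-1};1)$, with $z$ a root of unity and $(k,z)\ne(1,1)$. A complete set of relations is
$$\mathrm{Li}_k(z)=m^{k-1}\sum_{u^m=z}\mathrm{Li}_k(u),\qquad m\in\mathbb Z\setminus\{0\},\quad (k,z)\neq(1,1).$$

Put $\ell(z|t)=\sum_k\mathrm{Li}_k(z)t^{k-1}$ and $T_i=t_1+\dots+t_i$, and define

$$Z(z|t)=(-1)^n\sum_{k_1,\dots,k_n\ge1}I(0;z_1^{-1},0^{k_1-1},\dots,z_n^{-1},0^{k_n-1};1)\prod_iT_i^{k_i-1}.$$

In the notation of §1.2, $Z(z|t)=Z(v,\alpha,e^{t_1v_1+\dots+t_nv_n})$.

Logarithms of roots of unity vanish in $A$, so integrals of depth zero and positive weight vanish. Hence every nonzero term of (M1), other than $I\otimes1$, has a left factor of smaller depth. This gives $D_n\subset C_n$.

The left factor has depth $n-1$ exactly when there is one nonempty gap, containing one nonzero letter. For such a gap, path composition gives $I(a;w;b)=I(0;w;b)-I(0;w;a)$. We have $I(0;w;0)=0$, and for $b\neq 0$ the shuffle relations give

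$$\sum_{r,s}I(0;0^r,c,0^s;b)\,T^rT'^s=-\ell(b/c\,|\,T'-T).$$

Collecting terms, we obtain modulo $D_{n-2}\otimes A$

$$\Delta Z-Z\otimes1\equiv\sum_{i=1}^nZ(z^{(i)}|t^{i\to i+1})\otimes\ell\Big(\frac{z_i}{z_{i+1}}\Big|t_i\Big)-\sum_{i=2}^nZ(z^{(i)}|t^{i\to i-1})\otimes\ell\Big(\frac{z_i}{z_{i-1}}\Big|t_i\Big).\tag{2}$$

Here $z_{n+1}=1$, and $z^{(i)}$ omits $z_i$. The tuple $t^{i\to j}$ omits $t_i$ and adds it to $t_j$; nothing is added if $j=n+1$. The same formula appears coefficientwise in [H1, §2].

## 3. Logarithmic forms over the adeles

Let $V$ be a rational vector space of dimension $n$. For $x\in X_V$, call a vector $v$, or the line it spans, *regular at $x$* if $x(v)\neq0$ in $\mathbb A_f$. This is an open condition on $x$. The other vectors form the subspace $\ker x$, which is proper if $x\ne0$.

View vectors as linear functions on $V^*$. Let $\Omega(x)$ be the $\mathbb Q$-algebra of forms generated by the $d\log v$ with $v$ regular at $x$. It is a union of Orlik–Solomon algebras. Brieskorn's decomposition [OT, Ch. 3] reads

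$$\Omega^j(x)=\bigoplus_{\dim W=j}\Omega_W(x),$$

where $\Omega_W(x)$ is spanned by the forms $d\log w_1\wedge\dots\wedge d\log w_j$, for bases of $W$ consisting of regular vectors. The space $\Omega_W(x)$ depends only on $x|_W$.

Write $S(X)$ for the locally constant, compactly supported functions on $X$. For $W\ne0$, let $F_W(V)$ be the space of locally constant, compactly supported, form-valued functions $f$ on $X_V$ with $f(x)\in\Omega_W(x)$ for all $x$. Put $F(V)=F_V(V)$. The group $GL(V)$ acts by $(gf)(x)=g\,(f(x\circ g))$.

Call a module *acyclic* if its group homology vanishes in all degrees, including degree zero.

**Theorem C.** *If $\dim V\ge2$ and $E$ is a polynomial representation of $GL(V)$, then $F(V)\otimes E$ is acyclic for the discrete group $GL(V)$.*

We will use the following observation. A complex of function spaces of this kind is exact if it is exact at each point $x$. Indeed, a lift of the value at $x$ remains valid near $x$, and one can partition the support into compact open sets.

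### 3.1. The bar complex

Put
$$\mathrm{Bar}_r(V)=\bigoplus_{V=W_1\oplus\dots\oplus W_r}F(W_1)\otimes\dots\otimes F(W_r),$$
the sum running over ordered decompositions into nonzero subspaces. Wedge products of adjacent factors define the usual bar differential $\mathrm{Bar}_r\to\mathrm{Bar}_{r-1}$. Let $B(V)$ be its kernel on $\mathrm{Bar}_n(V)$.

Thus $B(V)$ consists of functions whose value at $x$ lies in the following space $B(V)_x$. Its elements are the combinations of words $d\log w_1\otimes\dots\otimes d\log w_n$, with $(w_i)$ a basis of vectors regular at $x$, that are *integrable*: wedging any two adjacent slots gives zero.

**Lemma 1.** *The sequence $0\to B(V)\to\mathrm{Bar}_n(V)\to\dots\to\mathrm{Bar}_1(V)\to0$ is exact.*

*Proof.* Everything vanishes at $x=0$, so fix $x\neq0$. Let $\mathcal L_n$ be a finite set of regular lines spanning $V$. For distinct $l,l'\in\mathcal L_n$, the space $(l+l')\cap\ker x$ is zero or a line. Choose a hyperplane $H$ containing none of these lines and no member of $\mathcal L_n$. Then

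$$\mathcal L_{n-1}=\{(l+l')\cap H:\ l\ne l'\in\mathcal L_n\}\tag{3}$$

consists of regular lines and spans $H$. Repeat the construction inside $H$.

In the resulting union $\bigcup_j\mathcal L_j$, the plane spanned by two members of $\mathcal L_j$ contains a member of $\mathcal L_{j-1}$. The arrangement is therefore supersolvable [BEZ, Thm. 4.3], and its Orlik–Solomon algebra is Koszul [SY].

Hence $\Omega(x)$ is a directed union of Koszul algebras. The degree $n$ part of its bar complex has homology only in length $n$. This complex is graded by the subspace $W_1+\dots+W_r$, and our complex at $x$ is the summand belonging to $V$. ∎

### 3.2. Generators of $B(V)$

For independent vectors $v=(v_1,\dots,v_r)$, put $v_{r+1}=0$ and define $J[\emptyset]=1$ and

$$J[v]=\sum_{i=1}^rJ[v^{(i)}]\otimes d\log(v_i-v_{i+1})-\sum_{i=2}^rJ[v^{(i)}]\otimes d\log(v_i-v_{i-1}).\tag{4}$$

This is the symbol of the hyperlogarithm $I(a_0;v_1,\dots,v_r;0)$ in the limit where the constant $a_0$ tends to infinity. Consequently $J[v]$ is integrable. For jointly independent tuples $v,v'$, it also follows that

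$$J[v]\star J[v']=\sum_uJ[u],\tag{5}$$

where $\star$ is the shuffle product of words and $u$ runs over the shuffles of $v$ and $v'$.

Call $J[v]$ *regular at $x$* if all $v_i$ and all $v_i-v_j$ with $i\neq j$ are regular at $x$.

**Lemma 2.** *The space $B(V)$ is spanned by the functions $1_{v,\alpha}J[v]$, where $v$ is a basis and the $\alpha_i$ are distinct and nonzero.*

*Proof.* These functions belong to $B(V)$. We first show, by induction on $n$, that $B(V)_x$ is spanned by regular $J[v]$. The case $n=1$ is clear. The argument is the fibration method for hyperlogarithms, as in [Br1].

Let $0\neq\xi\in B(V)_x$. Let $\mathcal L_n$ be the set of its letters, and choose $H=\ker a$ as in (3). Call the letters in $\mathcal L_n$ *vertical*, and represent them by vectors with $a(v)=1$. Call regular lines in $H$ *horizontal*. We prove the claim for all elements of $B(V)_x$ whose letters are of these two kinds.

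The two-forms generated by these letters decompose as
$$\Omega^2_{\rm hor}\oplus\bigoplus_{v\ \rm vertical}d\log v\wedge\Omega^1_{\rm hor}.$$
The sum is direct, as one sees by taking residues along $v=0$. It contains all products because
$$d\log v\wedge d\log v'=(d\log v-d\log v')\wedge d\log(v-v').$$

Let $r$ be the largest number of vertical letters in a word of $\xi$, and let $\xi_r$ be the part with exactly $r$. We have $r\ge1$, since horizontal letters do not span $V$.

Take the components with $r$ vertical factors in the integrability conditions. They say that the coefficients of $\xi_r$ are unchanged when adjacent vertical and horizontal letters are swapped. They also say that $\xi_r$ is integrable in adjacent horizontal slots. Hence
$$\xi_r=\sum_w w\star\eta_w,$$
where $w$ runs over vertical words of length $r$, and each $\eta_w$ is horizontal and integrable. Splitting $\eta_w$ according to the span $W$ of its letters writes it as a sum of elements of spaces $B(W)_x$, with $W$ complementary to the span of $w$.

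By (3), $J[w]$ is regular. By (4), it equals $w$ plus words with fewer vertical letters. So subtracting $\sum_wJ[w]\star\eta_w$ lowers $r$. By induction on $r$ and $n$, the element $\xi$ is a combination of products $J[v]\star J[v']$ of regular symbols.

Scaling all of $v'$ by $c\in\mathbb Q^\times$ does not change $J[v']$. For all but finitely many $c$, every $v_i-cv'_j$ is regular. Now (5) proves the claim at $x$.

Since regularity is open, $B(V)$ is spanned by functions $1_OJ[v]$, with $O$ compact open and $J[v]$ regular on $O$. For sufficiently divisible $m$, the function $1_O$ is a sum of functions $1_{v/m,\alpha}$ with disjoint supports, and $J[v/m]=J[v]$. Regularity on each support forces the $\alpha_i$ to be distinct and nonzero. ∎

## 4. Theorem C implies Theorems A and B

**Dimension one.** Let $L$ be a line. Then $F(L)=S(X_L\setminus0)\,d\log v$. The space $S(X_L\setminus 0)$ is generated by the $1_{v,\alpha}$ with $\alpha\ne0$, subject to
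$$1_{v,\alpha}=\sum_{m\beta=\alpha}1_{v/m,\beta}\qquad(m\in\mathbb Z\setminus0).$$
Define
$$\mathrm{ev}(1_{v,\alpha}\,d\log v\otimes e^{tv})=\ell(e^{2\pi i\alpha}|t).$$

This gives an isomorphism $(F(L)\otimes\mathrm{Sym}\,L)_{GL(L)}\cong\mathrm{Prim}$. In weight $1$, the presentation of the coinvariants is exactly (M2). In weight $k\ge2$, (M2) also allows $\alpha=0$, which amounts to replacing $S(X_L\setminus0)$ by $S(X_L)$. That does not change the coinvariants, because the quotient $L^{\otimes(k-1)}$ is acyclic for $\mathbb Q^\times$.

**Dimension $n$.** For $V=\bigoplus W_i$ we have $\mathrm{Sym}\,V=\bigotimes\mathrm{Sym}\,W_i$. By Shapiro's lemma and the Künneth formula, $\mathrm{ev}^{\otimes n}$ identifies the coinvariants of $\mathrm{Bar}_n(V)\otimes\mathrm{Sym}\,V$ with $\mathrm{Prim}^{\otimes n}$.

If $r<n$, every decomposition into $r$ parts has a part of dimension at least $2$. So Theorem C shows in the same way that $\mathrm{Bar}_r(V)\otimes\mathrm{Sym}\,V$ is acyclic. Lemma 1 then gives

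$$\mathrm{ev}:\big(B(V)\otimes\mathrm{Sym}\,V\big)_{GL(V)}\xrightarrow{\ \sim\ }\mathrm{Prim}^{\otimes n}.\tag{6}$$

We claim that

$$\mathrm{ev}\big(1_{v,\alpha}J[v]\otimes f\big)=\Delta^{[n]}Z(v,\alpha,f).\tag{7}$$

It suffices to take the generating series $f=e^{t\cdot v}$. For $j=i\pm1$, with $\alpha_{n+1}=0$, we have
$$1_{v,\alpha}=1_{v^{(i)},\alpha^{(i)}}\cdot1_{v_i-v_j,\ \alpha_i-\alpha_j},\qquad t\cdot v=t^{i\to j}\cdot v^{(i)}+t_i(v_i-v_j).$$
So the recursions (2) and (4) agree term by term, and (7) follows by induction.

*Proof of Theorem A.* By Lemma 2, (6) and (7), the images of the regular values of depth $n$ span $\mathrm{Prim}^{\otimes n}$. Since $\Delta^{[n]}$ is injective on $C_n/C_{n-1}$, these values span $C_n/C_{n-1}$. Induction gives $D_n=C_n$. Finally, $A=\bigcup C_n$. ∎

*Proof of Theorem B.* We use the following result of [CRR] (see §1.2 there). The space of all integrable combinations of words whose letters form a basis of $V$ is equivariantly isomorphic to $\mathrm{St}(V)\otimes\mathrm{St}(V)$, where $\mathrm{St}$ is the Steinberg module. The element $J[v]$ is their truncated symbol of $\mathrm{Li}_{1,\dots,1}$, and it corresponds to
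$$[v_n,\dots,v_1]\otimes[v_n,\,v_{n-1}-v_n,\dots,v_1-v_2].$$

Identify the second factor with $\mathrm{St}(V^*)$ by taking dual bases. The basis dual to $(v_i-v_{i+1})_i$ is $(y_1+\dots+y_i)_i$. Embed both Steinberg modules in differential forms by the Orlik–Solomon map $[w_1,\dots,w_n]\mapsto\bigwedge d\log w_i$. Then divide by the invariant volume form on $V^*\times V$.

This equivariant injection sends $J[v]$ to the pair of fractions in $\langle v,\alpha,f\rangle$, up to a sign depending only on $n$. By Lemma 2 it identifies $B(V)\otimes\mathrm{Sym}\,V$ with $\mathrm{Con}_n$. Now apply (6), (7) and Theorem A. ∎

*Proof of the Corollary.* An element acting trivially on the groupoids acts trivially on their weight-graded pieces, so it is unipotent. It agrees with the identity on every motivic iterated integral, hence on $A$. This proves (1).

The ring $\mathcal H$ of effective motivic periods, formed with the canonical rational fibre functor and the Betti realization, is graded and satisfies $\mathcal H/2\pi i\,\mathcal H=A$ (see [H1, §1.2]). By Theorem A and induction on the weight, $\mathcal H$ is spanned by regular values times powers of $2\pi i$. Apply the period map, and use the shuffle product and the identity $2\pi i=4(\mathrm{Li}_1(i)-\mathrm{Li}_1(-i))$. This proves the first sentence of (2).

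The listed categories map to $\mathrm{MT}_{\rm cyc}$ by base change. Indeed, $p=\prod_{1\ne z\in\mu_p}(1-z)$, cyclotomic units have finite index in all units, and $1-e^{2\pi i/p^r}$ generates the only prime above $p$ in $\mathbb Z[\mu_{p^r}]$.

The numbers in (3) are effective periods of the motivic fundamental groupoid of $\mathbb P^1$ minus rational points, which is mixed Tate over $\mathbb Q$ [DG]. ∎

## 5. Proof of Theorem C: reduction to lines

Extend scalars to $\mathbb C$ and write $G=GL(V)$. We may assume that $E$ is irreducible, of degree $e\geq 0$. We use induction on $n\ge2$.

Put $N^0=S(X_V\setminus0)$. Contraction with the Euler vector field is a differential on $\Omega(x)$. For $x\ne0$ it is exact, since wedging with $d\log v$ for a regular $v$ is a contracting homotopy. We obtain an exact sequence

$$0\to F(V)\to\bigoplus_{\dim W=n-1}F_W(V)\to\dots\to\bigoplus_{\dim L=1}F_L(V)\to N^0\to0.\tag{8}$$

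Let $P_W$ be the stabilizer of $W$. For a line $L$, identify $F_L(V)$ with the space $N_L\subset N^0$ of functions supported on $\{x|_L\ne0\}$. By (8) and Shapiro's lemma, Theorem C follows from the next two statements.

**Proposition 3.** *Suppose $2\le\dim W<n$ and Theorem C holds for $W$. Then $F_W(V)\otimes E$ is acyclic for $P_W(\mathbb Q)$.*

**Proposition 4.** *For $n\ge2$, the natural map*
$$H_*(P_L(\mathbb Q);E\otimes N_L)\to H_*(G(\mathbb Q);E\otimes N^0)$$
*is an isomorphism.*

We first make a computation valid for any $0\ne W\ne V$. Choose a complement $W'$, of dimension $c$. Then $P_W=M\ltimes U$, with $M=GL(W)\times GL(W')$ and $U=\mathrm{Hom}(W',W)$. Put
$$N=F_W(V)=F(W)\otimes S(X_{W'}).$$
The group $U(\mathbb A_f)$ and the centre of $M(\mathbb A_f)$ act smoothly on $N$. Write $N_U$ for the $U(\mathbb A_f)$-coinvariants. Taking these coinvariants is an exact functor.

For a prime $p$, let $x_p$ and $x'_p$ be the $p$-components of $x|_W$ and $x|_{W'}$. Let $\int_p$ denote integration over $x'_p$. Let $N^{[p]}\subset N$ consist of the functions vanishing on $\{x_p=0\}$. Since $\Omega_W(x)=0$ when $x|_W=0$, we have $N=\sum_pN^{[p]}$.

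**Lemma 5.**

(a) *The scalar $p\in GL(W')(\mathbb Q_p)$ acts by $p^c$ on the image of $N^{[p]}$ in $N_U$.*

(b) *The scalar $p\in GL(W)(\mathbb Q_p)$ acts trivially on the image of $\ker\int_p$ in $N_U$.*

*Proof.* Suppose $h\in N^{[p]}$ and $\int_ph=0$. An element $u\in U(\mathbb Q_p)$ translates $x'_p$ by $x_p\circ u$. On the support of $h$, the component $x_p$ stays in a compact set avoiding $0$. So the average of $h$ over a sufficiently large lattice in $U(\mathbb Q_p)$ is, at each point, a multiple of $\int_ph=0$. Thus $h$ vanishes in $N_U$.

Write $z$ for the scalar in question. Apply this observation to $h=zf-p^cf$ in case (a), and to $h=zf-f$ in case (b). ∎

*Proof of Proposition 3.* Central elements act trivially on homology. So a module is acyclic if some central element acts on it as $\lambda\tau$, where $|\lambda|\ne1$ and every vector is fixed by a power of $\tau$. The same holds for a countable sum of such submodules, by filtering by partial sums.

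Filter $E$ so that $U$ acts trivially on the graded pieces $E'$. Then
$$H_a(U(\mathbb Q);N\otimes E')=N_U\otimes\Lambda^aU\otimes E'.$$
This holds because $U(\mathbb Q)$ is dense in $U(\mathbb A_f)$ and is a union of lattices, each of which acts on $N$ as a sum of characters of finite order.

By the Hochschild–Serre spectral sequence, it suffices to show that $N_U\otimes E_1\otimes E_2$ is $M(\mathbb Q)$-acyclic for each irreducible summand $E_1\otimes E_2$ of $\Lambda^aU\otimes E'$. Here $E_1$ is a polynomial representation of $GL(W)$, of some degree $d\ge a$.

The rational number $p$ is a unit at every prime other than $p$. So on a smooth module, a rational scalar $p$ acts as its $p$-component times an operator $\tau$ as above.

*Case $d=0$.* Then $a=0$ and $E_2$ has degree $e$. By Lemma 5(a), the rational scalar $p\in GL(W')$ acts as $p^{c+e}\tau$ on the submodule coming from $N^{[p]}$. These submodules span the whole module, which is therefore acyclic.

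*Case $d>0$.* Integration over $X_{W'}$ gives an $M(\mathbb Q)$-equivariant surjection
$$N_U\to F(W)\otimes|\det\nolimits_{W'}|.$$
After tensoring with $E_1\otimes E_2$, the target is acyclic by Theorem C for $W$. The kernel is the sum of the images of the spaces $\ker\int_p$. By Lemma 5(b), the rational scalar $p\in GL(W)$ acts as $p^d\tau$ on the $p$-th of these, tensored with $E_1\otimes E_2$. So the kernel is acyclic as well. ∎

## 6. Proof of Proposition 4

Take $V=\mathbb Q^n$, $L=\mathbb Qe_1$, $P=P_L$ and $M=GL_1\times GL_{n-1}$. Let $\nu$ be the idele norm. The *exponent* of an idele class character $\theta$ is the real number $t$ with $|\theta|=\nu^t$. All inductions are unnormalized.

### 6.1. Results quoted from the theory of automorphic forms

Put $K=O(n)\mathbb R_{>0}$. Let $H$ be $G$ or a standard parabolic subgroup. We write $\mathrm{Ext}_H$ for Ext in the category of $(\mathfrak h,K\cap H(\mathbb R))$-modules with a commuting smooth action of $H(\mathbb A_f)$. Positive real scalars $a$ always act by $a^e$.

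Let $\mathcal A(G)$ and $\mathcal A(M)$ be the spaces of automorphic forms with this scalar action. Put $\mathcal A_P=\mathrm{Ind}_P^G\mathcal A(M)$, and let $\mathrm{ct}:\mathcal A(G)\to\mathcal A_P$ be the constant term.

**(F1) Cohomology is automorphic.** For smooth modules $N$ there are natural isomorphisms
$$H_*(G(\mathbb Q);E\otimes N)^\vee=\mathrm{Ext}^*_G(E\otimes N,\mathcal A(G)),$$
$$H_*(P(\mathbb Q);E\otimes N)^\vee=\mathrm{Ext}^*_P(E\otimes N,\mathcal A(M)).$$
If $N$ is a $G(\mathbb A_f)$-module, Frobenius reciprocity identifies the last group with $\mathrm{Ext}^*_G(E\otimes N,\mathcal A_P)$. Restriction from $G(\mathbb Q)$ to $P(\mathbb Q)$ is then induced by $\mathrm{ct}$.

This is a reformulation of Franke's theorem [Fr, Thm. 18]. For $N=C_c^\infty(H(\mathbb A_f)/K_f)$, de Rham's theorem identifies the left side with the relative Lie algebra cohomology of smooth functions on $H(\mathbb Q)\backslash H(\mathbb A)/K_f$, with coefficients in $E^\vee$ [BW, Ch. VII]. By van Est's theorem, averaging over the unipotent radical does not change this cohomology. Franke's theorem says that smooth functions may be replaced by automorphic forms. For $M$ there is one extra central direction, along which both smooth functions and exponential polynomials satisfy the Poincaré lemma. A general $N$ is resolved by direct sums of these projective modules.

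**(F2) Cuspidal support.** The spaces $\mathcal A(G)$ and $\mathcal A_P$ decompose according to cuspidal support $\sigma$, compatibly with $\mathrm{ct}$ [MW2, III.2; FS]. On each summand, the centre of $U(\mathfrak g)$ and the Bernstein centre at each prime act through the generalized eigencharacters determined by $\sigma$. A support is determined by its Satake parameters at almost all primes [JS, II, Thm. 4.4].

By Wigner's lemma, only supports with the infinitesimal character of $E$ contribute to Ext. By Harish-Chandra's finiteness theorem, finitely many of these contribute at each level $K_f$. So Ext is the product of the contributions of the individual supports.

We twist all supports by $\nu^{(n+1)/2}$. Explicitly, let $Q$ be the standard parabolic with blocks of sizes $n_1,\dots,n_r$, and put $d_j=n_1+\dots+n_j$. Let $\theta=\prod\theta_j\circ\det_j$, where $\theta_j$ has exponent $t_j$. Then $\mathrm{Ind}_Q^G\theta$ has support the union of the *segments*
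$$\Sigma_j=\{\theta_j\nu^m:\ d_{j-1}<m\le d_j\}.$$
For example, the trivial representation has support $\{\nu,\dots,\nu^n\}$. Put
$$I(Q,\theta)=\mathrm{Ind}_Q^G\big(\theta\otimes\mathbb C[\mathfrak a_Q/\mathfrak a_G]\big).$$
The last factor consists of the polynomials in the $\log|\det_j|$ that are invariant under scalars.

**(F3) Franke's filtration.** Suppose $\sigma$ consists of characters with distinct integer exponents. Then $\mathcal A(G)_\sigma$ has a finite filtration whose associated graded module is $\bigoplus I(Q,\theta)$. The sum runs over the partitions of $\sigma$ into segments $\Sigma_1,\dots,\Sigma_r$, arranged in **decreasing** order of exponents.

The summand with $Q=G$, if present, is the smallest step of the filtration. Each summand is realized by main values of derivatives of its Eisenstein series. For maximal $Q$, the main value is the constant Laurent coefficient.

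This is [Fr, Thm. 14] with fixed support [FS], combined with the classification of the discrete spectrum [MW1]. By that classification, a discrete representation supported on characters is a character of the determinant.

**(F4) The Eisenstein series of type $(1,n-1)$.** Let $\omega$ be a character of finite order times $\nu^m$, with $m\ge n$ an integer. Let $\theta^0$ be the character of $M$ with $\theta_1=\omega\nu^{-1}$ and $\theta_2=\nu^{-1}$. Extend $h=(n-1)\log|\det_1|-\log|\det_2|$ to $G(\mathbb A)$ by the Iwasawa decomposition.

For $f\in\mathrm{Ind}_P^G\theta^0$, the series $\mathrm{Eis}(fe^{sh})$ is holomorphic at $s=0$ unless $\omega=\nu^n$. In that case it has at most a simple pole, with constant residue [JS, I, §4].

Its constant term along $P$ is $fe^{sh}+f'_s$, where $GL(L)(\mathbb A)$ acts on $f'_s$ on the left by $\nu^{-s}$. The two terms come from the two $P$-orbits on lines. In the second, $L$ receives the first entry $\nu^{1-s}$ of the segment of the second block.

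### 6.2. The argument

We use one principle throughout. Let $z$ be a central element of a group, or of a Bernstein centre. If $z$ acts by $\lambda$ on the first argument of Ext and $z-\lambda$ is invertible on the second, then Ext vanishes. Vanishing passes to extensions and to countable increasing unions in the first argument.

For a parabolic subgroup whose unipotent radical acts trivially on the second argument, we may first replace $N$ by its coinvariants $N_U$. We can then take $z$ in the centre of the Levi subgroup.

Put $\Psi(\Pi)=\mathrm{Ext}^*_G(E\otimes N^0,\Pi)$.

**Step 1: reformulation.** Write $\mathcal A(M)=\mathcal A(M)^0\oplus\mathcal A(M)'$, according to whether the generalized eigencharacter of $GL(L)(\mathbb A)$ has exponent zero or not. Then

$$\mathrm{Ext}^*_P(E\otimes N_L,\mathcal A(M)^0)=0,\qquad\mathrm{Ext}^*_P(E\otimes N^0/N_L,\mathcal A(M)')=0.\tag{9}$$

For the first equality, the centre of $GL_{n-1}(\mathbb A)$ has exponent $e$ on $\mathcal A(M)^0$. So the scalar $p\in GL_{n-1}(\mathbb Q_p)$ acts there with eigenvalues of modulus $p^{-e}\le1$. By Lemma 5(a), it acts by $p^{n-1}>1$ on $(N_L^{[p]})_U$. Now use $N_L=\sum_pN_L^{[p]}$.

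For the second, $N^0/N_L$ consists of functions on $\{x|_L=0\}$. The scalar $p\in GL(L)(\mathbb Q_p)$ acts trivially on these, and it has no eigenvalue of modulus $1$ on $\mathcal A(M)'$.

Put $\mathcal A'_P=\mathrm{Ind}_P^G\mathcal A(M)'$, and let $\mathrm{ct}'$ be the corresponding component of $\mathrm{ct}$. By (F1) and (9), the dual of the map in Proposition 4 is
$$\Psi(\mathrm{ct}'):\Psi(\mathcal A(G))\to\Psi(\mathcal A'_P).$$
We prove that it is bijective, one support $\sigma$ at a time.

**Step 2: the supports that contribute.** Let $p$ be a prime at which $\sigma$ is unramified, and put $V_p^*=\mathrm{Hom}(V,\mathbb Q_p)$. Mellin transforms along scalars embed $S(V_p^*)$ in a product of spaces of homogeneous functions on $V_p^*\setminus0$. These spaces are induced from characters $1\otimes\chi$ of $GL_{n-1}\times GL_1$. So their supports contain $\nu_p,\dots,\nu_p^{n-1}$.

Suppose $\nu_p^m\notin\sigma_p$ for some $1\le m\le n-1$. By [Be], there is an element of the Bernstein centre equal to $\prod_i(\chi_i(p)-p^{-m})$ on unramified supports $\{\chi_i\}$, and equal to zero on the other components. It kills $S(V_p^*)$, hence $N^0$. It is invertible on $\mathcal A(G)_\sigma$ and $\mathcal A'_{P,\sigma}$. So $\Psi$ vanishes on both.

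We may therefore assume that $\sigma_p$ contains $\nu_p,\dots,\nu_p^{n-1}$ for almost all $p$. The remaining parameter is determined by the central character. By (F2),

$$\sigma=\{\nu,\nu^2,\dots,\nu^{n-1},\omega\}\tag{10}$$

for some idele class character $\omega$.

Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the highest weight of $E$. In our normalization its infinitesimal character is $\{\lambda_{n+1-j}+j\}$, a set of distinct positive integers. Hence $\omega$ is a character of finite order times $\nu^m$, with $m\ge n$ an integer. In particular, (F3) and (F4) apply.

**Step 3: a condition on the graded pieces.** We claim that $\Psi(I(Q,\theta))=0$ unless there is an $i\in\{1,\dots,r+1\}$ with

$$t_j=0\ \text{ for }j<i,\qquad t_j=-1\ \text{ for }j>i.\tag{11}$$

Fix a prime $p$, and let $0=W_0\subset\dots\subset W_r=V$ be the flag of $Q$. Stratify $V_p^*$ by the least $i$ such that the linear form is nonzero on $W_i$, with $i=r+1$ for the origin. This gives a finite filtration of $S(X_V)$.

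On stratum $i\le r$, the unipotent radical of $Q(\mathbb Q_p)$ fixes the restriction to $W_i$. It acts transitively on the remaining coordinates and preserves their Haar measure. So its coinvariants are given by integrating over those coordinates.

On these coinvariants, the scalar $p$ of the $j$-th block acts by $1$ if $j<i$, and by $p^{n_j}$ if $j>i$. On stratum $r+1$, and on the trivial module $S(X_V)/N^0$, all these scalars act by $1$. On $\theta\otimes\mathbb C[\mathfrak a_Q/\mathfrak a_G]$, the $j$-th scalar has a single generalized eigenvalue, of modulus $p^{-n_jt_j}$.

If (11) fails for every $i$, Frobenius reciprocity and our principle give vanishing of Ext for both $S(X_V)$ and $S(X_V)/N^0$. Hence Ext vanishes for $N^0$, as claimed.

**Step 4: only one piece survives.** Put $I_0=I(P,\theta^0)$, with $\theta^0$ as in (F4). Under (11), the segments $\Sigma_j$ with $j\ne i$ are in **increasing** order.

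Consider a piece of $\mathcal A(G)_\sigma$ with $r\ge2$ that satisfies (11). Its segments are decreasing by (F3), so $r=2$ and $i\in\{1,2\}$. Also $\omega\in\Sigma_1$, since $\omega$ has the largest exponent.

* If $i=2$, the exponents of $\Sigma_1$ are $1,\dots,d_1$ with $d_1<n$. This is impossible.
* If $i=1$, the exponents of $\Sigma_2$ are $d_1,\dots,n-1$. Then $\Sigma_1=\{\nu,\dots,\nu^{d_1-1},\omega\}$, which is a segment only if $d_1=1$. The piece is $I_0$.

A piece with $r=1$ occurs only for $\omega=\nu^n$, and it is the space $\mathbb C$ of constants. We show that $\Psi(\mathbb C)=0$.

Filter $N^0$ according to the least prime at which $x$ is nonzero. The quotient at $p$ is $S(V_p^*\setminus0)$ tensored with a module on which $G(\mathbb Q_p)$ acts trivially. The module $S(V_p^*\setminus0)$ is compactly induced from the stabilizer $\mathbb Q_p^{n-1}\rtimes GL_{n-1}(\mathbb Q_p)$ of a nonzero linear form. The modulus character of this stabilizer is $|\det|^{\pm1}$. By Shapiro's lemma, the smooth homology of $G(\mathbb Q_p)$ on $S(V_p^*\setminus 0)$ is therefore $H_*(GL_{n-1}(\mathbb Q_p);|\det|^{\pm1})$. This vanishes, because $n\ge2$ and the centre acts nontrivially. Hence $\Psi(\mathbb C)=0$.

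Finally, apply (F3) to $GL_{n-1}$. It shows that $\mathcal A'_{P,\sigma}$ is filtered by the $I(Q,\theta)$ with $n_1=1$, $t_1\ne0$, and $\Sigma_2,\dots,\Sigma_r$ decreasing. Condition (11) forces $i=1$, then $r=2$, and then $\Sigma_2=\{\nu,\dots,\nu^{n-1}\}$. Again the only surviving piece is $I_0$, which here is a submodule. Thus

$$\Psi(I_0)\xrightarrow{\ \sim\ }\Psi(\mathcal A'_{P,\sigma}).\tag{12}$$

**Step 5: comparison.** Let $\bar{\mathcal A}$ be the quotient of $\mathcal A(G)_\sigma$ by the constants it contains. By Step 4, $\Psi(\mathcal A(G)_\sigma)=\Psi(\bar{\mathcal A})$. The map $\mathrm{ct}'$ kills constants, so it factors through $\bar{\mathcal A}$. Define

$$\varepsilon:I_0\to\bar{\mathcal A},\qquad fh^k\mapsto k!\cdot\big(\text{coefficient of }s^k\text{ in }\mathrm{Eis}(fe^{sh})\big).$$

By (F4), the series is holomorphic at $s=0$ modulo constants, so $\varepsilon$ is a homomorphism of modules. By (F3), it lifts the summand $I_0$ of the associated graded module. It is therefore injective, and its cokernel is filtered by the other pieces with $r\ge2$. By Steps 3 and 4, $\Psi(\varepsilon)$ is an isomorphism.

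By (F4), the Laurent coefficients of $f'_s$ at $s=0$ have exponent zero on $GL(L)$. Hence $\mathrm{ct}'\circ\varepsilon$ is the inclusion $I_0\subset\mathcal A'_{P,\sigma}$. By (12), $\Psi(\mathrm{ct}'\circ\varepsilon)$ is an isomorphism, and therefore so is $\Psi(\mathrm{ct}')$.

This proves Proposition 4. Theorem C follows, and with it Theorems A and B. ∎
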